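# Landau damping without spatial decay for the screened Vlasov–Poisson system in $\mathbb R^d$, $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear Landau damping near Penrose-stable equilibria of the screened Vlasov–Poisson system, massless electrons included, for finitely smooth perturbations that are neither localized nor periodic. The perturbation has to be small and to vary on a length scale $h(x)$ such that the averages of $h^{-2}$ on balls of radius $R$ are $O(R^{-2})$. The electric field then decays like $t^{-1}$, and we show that the exponent $2$ cannot be lowered. Our estimates are uniform in the Debye length and hold for the quasineutral equation. When the datum tends at infinity to a limit depending on the direction, the solution converges to a nonlinear self-similar solution of the quasineutral equation.

## 1. Introduction

We study the large-time behavior of the system
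$$
\begin{cases}\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=-\nabla_xU,\\ -\ell^2\Delta U+U=\rho+A(U),\qquad \rho=\int_{\mathbb R^d}F\,dv-1,\end{cases}\tag{1.1}
$$
for $x,v\in\mathbb R^d$, $d\ge3$. Here $F$ is the distribution of ions and $\ell\ge0$ is the Debye length. The choice $A=0$ gives the screened system, and $A(U)=1+U-e^U$ describes massless electrons. For $\ell=0$ these become the Vlasov–Benney and kinetic isothermal Euler equations. We prescribe
$$F|_{t=0}=F_0=\mu(v)+f_0(x,v),$$
where $f_0$ varies near $x$ on a length scale $h(x)$. We work under three assumptions.

**Assumption 1.** The equilibrium $\mu$ is a Schwartz function of integral $1$ and satisfies the Penrose condition
$$
\inf_{\operatorname{Re}p\ge0,\ \xi\in\mathbb R^d}|D_\mu(p,\xi)|>0,\qquad D_\mu(p,\xi)=1+\frac{|\xi|^2}{1+|\xi|^2}\int_0^\infty e^{-ps}s\,\widehat\mu(s\xi)\,ds .
$$

**Assumption 2.** The function $A$ is smooth, with $A(0)=A'(0)=0$.

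**Assumption 3.** The function $h:\mathbb R^d\to[0,\infty)$ is $1$-Lipschitz and satisfies, with $\kappa=2$,
$$
\int_{B(x,R)}h^{-\kappa}\,dy\le C_hR^{d-\kappa}\qquad\text{for all }x\in\mathbb R^d,\ R>0.\tag{$H_\kappa$}
$$

Maxwellians satisfy Assumption 1. Assumption 3 implies $(H_\kappa)$ for some $\kappa\in(2,d]$ (Lemma 9.1), and we fix such a $\kappa$. The model case is $h=|x|$, where any $\kappa<d$ is allowed.

Nonlinear Landau damping is known in two settings. For periodic perturbations it was proved by Mouhot and Villani [21]; see also [2, 19], and [7] for massless electrons. These results require Gevrey regularity, and plasma echoes obstruct their extension to Sobolev spaces [1].

For localized perturbations of the screened system, Bedrossian, Masmoudi and Mouhot [3] showed that finite regularity suffices. Han-Kwan, Nguyen and Rousset [11] obtained the free transport rate up to a logarithm. Huang, Nguyen and Xu removed the logarithm, allowed a general $A$ [15], and treated $d=2$ [16]. Later work covers two species [22], large tori [13] and unscreened interactions [17, 18, 24]. For $\ell=0$, Han-Kwan and Rousset [12] proved local well-posedness and justified the quasineutral limit on short time intervals.

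To our knowledge, all nonlinear damping results on $\mathbb R^d$ assume that the perturbation decays in space. Our aim is to remove this assumption and to find what must replace it.

Put $\Sigma=\{h=0\}$ and $r(t,x)=t+h(x)$. Fix an integer $k\ge6$, let $\sigma=k+\frac12$ and $\sigma'=\sigma-5$, and let $m=m(d,k)$ be the large number chosen in Section 4. For data of class $C^{k+4}$ outside $\Sigma$, set
$$
[g]_a=\max_{|\alpha|+|\beta|\le k+4}\ \sup_{x\notin\Sigma,\ v}\ h(x)^{a+|\alpha|}\langle v\rangle^m|\partial_x^\alpha\partial_v^\beta g(x,v)|.\tag{1.2}
$$
For non-integer $s>0$, let $\mathcal C^s_a$ be the space of continuous functions on $(0,\infty)\times\mathbb R^d$ with
$$
\|u\|_{s,a}=\sup_{t>0,\ x}\ r(t,x)^a\,\big\|u\big(t,x+r(t,x)\,\cdot\,\big)\big\|_{C^s(B_{1/8})}<\infty .
$$
Thus $|\nabla^ju|\lesssim\|u\|_{s,a}r^{-a-j}$ for $j<s$. The norm $[\,\cdot\,]_0$ imposes no decay on the datum.

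**Theorem 1.1.** *Let Assumptions 1–3 hold and let $0\le a<\kappa$. There are $\varepsilon_0,\varepsilon_1,C>0$ such that, for every $\ell\ge0$ and every $f_0$ with $[f_0]_0\le\varepsilon_0$, system (1.1) has a unique global solution with $\|U\|_{\sigma,0}\le\varepsilon_1$. It has the following properties.*

*(i) For $b\in\{0,a\}$, $\ \|U\|_{\sigma,b}+\|\rho\|_{\sigma,b}\le C[f_0]_b$. In particular,*
$$\|E(t)\|_{L^\infty}\le C[f_0]_0\,t^{-1},\qquad \|E(t)\|_{L^\infty}\le C[f_0]_a\,t^{-1-a}.$$

*(ii) Two such solutions with the same $\ell$ satisfy*
$$\|U-U'\|_{\sigma',a}+\sup_{t,x}\,r^a\|F-F'\|_{L^1_v}\le C[f_0-f_0']_a .$$

*(iii) The solutions with Debye lengths $\ell$ and $0$ and the same datum satisfy*
$$\|U^\ell-U^0\|_{\sigma',2}+\sup_{t,x}\,r^2\|F^\ell-F^0\|_{L^1_v}\le C\ell^2[f_0]_0 .$$

For $h=|x|$, the theorem admits data that are homogeneous of degree zero in $x$. These are multidimensional Riemann data, and they determine the large-time dynamics.

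**Theorem 1.2.** *Let $h=|x|$ and $0<a\le2$, and let $f_*=f_*(x/|x|,v)$ satisfy $[f_*]_0\le\varepsilon_0$. The solution with $\ell=0$ and datum $\mu+f_*$ is self-similar: $F=\mathbf F(x/t,v)$ and $U=\Phi(x/t)$. Let $(F,U)$ now be the solution for any $\ell\ge0$ and any $f_0$ with $[f_0]_0\le\varepsilon_0$ and $[f_0-f_*]_a<\infty$.*

*(i) Uniformly in $z\in\mathbb R^d$,*
$$|U(t,tz)-\Phi(z)|+|tE(t,tz)+\nabla\Phi(z)|+\|F(t,tz,\cdot)-\mathbf F(z,\cdot)\|_{L^1}\lesssim\frac{[f_0-f_*]_a}{t^a}+\frac{\ell^2}{t^2}.$$

*(ii) If $\int f_*(\omega,v)\,dv$ is not constant on the sphere, then $t\|E(t)\|_{L^\infty}\to\|\nabla\Phi\|_{L^\infty}>0$.*

*(iii) Every characteristic $(X(t),V(t))$ satisfies $\nabla\Phi(V(t))\to0$ as $t\to\infty$.*

So the rate $t^{-1}$ is optimal. In case (ii) the particles do not scatter as in free transport: each velocity eventually leaves every compact subset of the nonempty open set $\{\nabla\Phi\ne0\}$.

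Finally, Theorem 1.1 fails if the exponent in Assumption 3 is lowered.

**Theorem 1.3.** *Let $\ell=1$ and $A=0$, let $\mu$ satisfy Assumption 1, and let $0<\kappa'<2$. There is a $1$-Lipschitz function $h\ge1$ satisfying $(H_{\kappa'})$ with the following property. For any $k,m$ in (1.2) and any $\varepsilon,\beta>0$, there are arbitrarily large $T$ and smooth $f_0$ with $[f_0]_0\le\varepsilon$ such that every solution with $U\in L^\infty([0,2T];W^{2,\infty})$ satisfies*
$$E=0\ \text{ on }[0,T],\qquad \sup_{T\le t\le2T}\|E(t)\|_{L^\infty}>T^{-\beta}.$$

**Remark 1.4.** Suppose that $S\cap B(x,R)$ can always be covered by $C(R/\varrho)^D$ balls of radius $\varrho\le R$. Then $\operatorname{dist}(\cdot,S)<\varrho$ on a proportion $O((\varrho/R)^{d-D})$ of the ball. Hence $\operatorname{dist}(\cdot,S)$ and $1+\operatorname{dist}(\cdot,S)$ satisfy $(H_\kappa)$ for $\kappa<d-D$. The data in Theorem 1.1 may therefore be singular, or carry infinitely many bumps of equal size, along any such set of codimension greater than two. By Lemma 9.1 and the Fefferman–Phong inequality [6], Assumption 3 is equivalent to Hardy's inequality $\|u/h\|_{L^2}\lesssim\|\nabla u\|_{L^2}$. We do not use this equivalence.

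**Remark 1.5.** For data decaying like $|x|^{-a}$ with $a<d$, the rate $\rho=O(t^{-a})$ is that of free transport. Such data may have infinite mass and energy. We use more derivatives than [15] and do not recover its endpoint $a=d$. Planar jumps, which underlie the self-similar plasma flows of [9], violate Assumption 3 and are not covered. Theorem 1.2(iii) resembles the behavior found by Herbst [14] for external potentials homogeneous of degree zero.

The proof meets two obstacles. First, a field of size $1/t$ is not integrable, so the characteristics do not stay near straight lines as they do in [11, 15]. We parametrize them by their two endpoints instead. A particle starting where $h\approx\delta t$ then distorts the free estimates by only a small power of $1/\delta$.

Second, the effective Debye length at time $t$ is $\ell/t$, so the Poisson equation provides no smoothing. We show that the derivative of the map $U\mapsto\rho$ is an operator of order zero. The particles just mentioned contribute about $\delta^{-2}$ times their proportion $\delta^\kappa$ to its norm, which explains the exponent $2$. This estimate is a counterpart of the averaging lemma of [12], for curved characteristics and singular amplitudes. Meyer's telescoping argument [20] turns it into a nonlinear bound without loss of derivatives. Self-similarity then follows from uniqueness in a scale-invariant class, as for the Navier–Stokes equations [4].

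Section 2 reduces (1.1) to an equation for $U$, and Section 3 inverts its linear part. Section 4 treats the characteristics, Section 5 the initial data and Section 6 the reaction term. The theorems are proved in Sections 7 and 8. The appendix contains the facts about function spaces.

**Notation.** Constants in $\lesssim$ may depend on $d,k,\mu,A,a,\kappa,C_h$, but not on $\ell$. Dividing $t,x,\ell,h$ by the same number preserves (1.1) and $(H_\kappa)$; we call this *scaling*. We write $(\chi_H)_{H\in2^{\mathbb Z}}$ for a smooth partition of unity on $\mathbb R^d\setminus\Sigma$ with $H/4\le h\le4H$ on $\operatorname{supp}\chi_H$ and $|\nabla^j\chi_H|\lesssim H^{-j}$. To construct it, mollify $\mathbf 1_{h>H}$ at scale $H/4$ and take successive differences.

## 2. Reduction to an equation for $U$

Let $U\in\mathcal C_0^\sigma$ satisfy $|\nabla U|\le\varepsilon/r$ and $|\nabla^2U|\le\varepsilon/r^2$, with $\varepsilon\le1/8$. Consider the characteristics
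$$X'=V,\qquad V'=-\nabla U(s,X),\qquad (X,V)(t)=(x,v).$$
Since $|V(s)-v|\le\varepsilon\log(t/s)$, the limit $X(0)$ exists and depends continuously on the parameters. If $X(0)\notin\Sigma$, then $r$ is bounded below on the curve, and the flow is regular up to $s=0$. In that case we set
$$F[U,g](t,x,v)=g(X(0),V(0)),$$
and otherwise we set $F[U,g]=0$.

For each $t$ the exceptional set is null. Indeed, the measure-preserving flow carries any bounded part of it, at a small time $s$, into
$$\{|X|\le C,\ h(X)\le Cs|\log s|,\ |V|\le C|\log s|\},$$
whose measure tends to $0$ by $(H_2)$. Thus $F[U,F_0]$ is a weak solution of the Vlasov equation with datum $F_0$, and it is classical if $\inf h>0$. By a *solution* of (1.1) we mean a pair $(F[U,F_0],U)$ that satisfies the Poisson equation.

Define
$$
\mathcal I(U,g)=\int F[U,g]\,dv,\qquad \mathcal R(U,g)\psi=\int_0^t\!\!\int\big(\nabla\psi\cdot\nabla_vF[U,g]\big)(s,X(s),V(s))\,dv\,ds .
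$$
Suppose first that $g$ vanishes where $h$ is small. Then $\partial_\theta F[U+\theta\psi,g]$ solves the Vlasov equation with zero datum and source $\nabla\psi\cdot\nabla_vF$. Writing $(X_\theta,V_\theta)$ for the characteristics of $U+\theta\psi$, we get
$$
F[U+\psi,g]-F[U,g]=\int_0^1\!\!\int_0^t\big(\nabla\psi\cdot\nabla_vF[U+\theta\psi,g]\big)(s,X_\theta(s),V_\theta(s))\,ds\,d\theta,\tag{2.1}
$$
$$
\mathcal I(U+\psi,g)-\mathcal I(U,g)=\int_0^1\mathcal R(U+\theta\psi,g)\psi\,d\theta.\tag{2.2}
$$
For general $g$ we apply these identities to $\chi_Hg$ and sum over $H$. Lemma 6.1 gives absolute convergence in $L^1_v$.

Put $\mathcal R_0=\mathcal R(0,\mu)$ and $\mathcal L=1-\ell^2\Delta-\mathcal R_0$. With $\mathcal G=\mathcal L^{-1}$, system (1.1) becomes
$$
U=\mathcal F(U):=\mathcal G\big[\mathcal I(U,F_0)-1-\mathcal R_0U+A(U)\big].\tag{2.3}
$$

## 3. The kernel $G$ and the operator $\mathcal G$

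We need a version of the kernel bounds of [11, 15] that is uniform in $\ell$. Let $\varpi=(1+\ell^2|\xi|^2)^{-1}$, $\omega=\xi/|\xi|$ and $K(s)=\varpi s\widehat\mu(s\omega)\mathbf 1_{s>0}$. The Fourier transform in $x$ gives
$$\widehat{\mathcal LU}=\varpi^{-1}\big(\widehat U+|\xi|K(|\xi|\,\cdot)*_t\widehat U\big).$$
Let $\Gamma$ solve the Volterra equation $\Gamma+K+K*\Gamma=0$, and let $Y_\ell$ be the kernel of $(1-\ell^2\Delta)^{-1}$. Then
$$
\mathcal GS=Y_\ell*_xS+G*_{t,x}S,\qquad \widehat G(t,\xi)=\varpi|\xi|\,\Gamma(|\xi|t).\tag{3.1}
$$

**Lemma 3.1.** *Let $G_j$ be the Littlewood–Paley piece of $G$ at $|\xi|\approx2^j$, $j\in\mathbb Z$. For all $n$ and $M$,*
$$|\nabla^nG_j(t,x)|\lesssim_{n,M}2^{j(d+1+n)}\big(1+2^j(t+|x|)\big)^{-M}.$$
*In particular, $|\nabla^nG(t,x)|\lesssim_n(t+|x|)^{-d-1-n}$.*

*Proof.* Regard $(\varpi,\omega)\in[0,1]\times\mathbb S^{d-1}$ as parameters. Since $K(0)=0$, the Laplace transform $\widetilde K(p)$ and all its derivatives in $(p,\varpi,\omega)$ are $O(\langle p\rangle^{-2})$ on $\operatorname{Re}p\ge0$. Rescaling $s$ in Assumption 1 gives $|1+\widetilde K|\gtrsim1$ for all parameters. So $\widetilde\Gamma=-\widetilde K/(1+\widetilde K)$ obeys the same bounds as $\widetilde K$.

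Inversion on the imaginary axis shows that $\Gamma$ and its parameter derivatives decay rapidly. Differentiating the Volterra equation gives the same for the derivatives in $s>0$. As $|\partial_\xi^\alpha(\varpi,\omega)|\lesssim|\xi|^{-|\alpha|}$ uniformly in $\ell$, we obtain $|\partial_\xi^\alpha\widehat G|\lesssim|\xi|^{1-|\alpha|}\langle t\xi\rangle^{-M}$. Integration by parts in $\xi$ concludes the proof. ∎

The kernel of $\mathcal R_0$ satisfies the same bounds. On a strip $[0,T]\times\mathbb R^d$, the kernels of $\mathcal L$ and $\mathcal G$ are therefore sums of a compactly supported distribution and an integrable function. Convolution with such kernels is associative on uniformly locally integrable functions and their derivatives. Hence (3.1) is a two-sided inverse of $\mathcal L$ on all the functions used below.

**Proposition 3.2.** *For $s\in\{\sigma,\sigma'\}$ and $0\le a<\kappa$, $\ \|\mathcal GS\|_{s,a}\lesssim\|S\|_{s,a}$.*

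*Proof.* Let $\|S\|_{s,a}=1$. By scaling, it suffices to bound $\mathcal GS(t_0)$ in $C^s(B(x_0,1/8))$ when $r(t_0,x_0)=1$. Note that $t_0\le1$. Take a smooth cutoff $\chi$ that equals $1$ where $|t-t_0|+|x-x_0|\le1/4$ and vanishes where this quantity exceeds $1/2$.

The function $\chi S$ is bounded in $L^\infty_tC^s_x$, and so is $Y_\ell*(\chi S)$. Lemma 3.1 gives $\|G_j\|_{L^1([0,1]\times\mathbb R^d)}\lesssim\min(1,2^j)$. The Littlewood–Paley characterization of $C^s$ then bounds $G*(\chi S)$.

For $(1-\chi)S$ the kernels are evaluated at distance at least $1/8$ from the origin, and we put all derivatives on them. For $|z|\ge1/8$ and $\ell>0$,
$$|\nabla^nY_\ell(z)|\lesssim\ell^{-d}|z/\ell|^{2-d}e^{-|z|/(2\ell)},$$
while $|\nabla^nG|\lesssim\langle z\rangle^{-d-1}$ in the relevant region. Both majorants are radial and decreasing, with bounded integrals. By $(H_\kappa)$ and Hölder's inequality, $|S|\le h^{-a}$ has bounded averages on all balls of radius at least $1/8$. So this contribution is bounded too. ∎

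## 4. Estimates for the characteristics

Let $\lambda\ge1$ and $0\le n\le k+1$. We call $U$ *$(\lambda,n)$-admissible* if
$$
|\nabla^jU|\le\varepsilon\lambda^{(j-4)_+}r^{-j}\qquad(1\le j\le n+4).\tag{4.1}
$$
In Sections 4–6, $U$ is $(\lambda,n)$-admissible, $0\le a<\kappa$, and $\varepsilon\le1/8$ is small. Constants do not depend on $\lambda$ or $\varepsilon$. In the proofs we scale to $t=1$ and write $R=r(1,x)$.

**Lemma 4.1.** *For all $x,y\in\mathbb R^d$ there is exactly one characteristic with $X(0)=y$ and $X(1)=x$. With $w=x-y$, it has the form*
$$X(s)=y+sw+u(s),\qquad |u(s)|\le\varepsilon s\log(1/s).$$

*Proof.* Let $g_0(s,\tau)=\min(s,\tau)(1-\max(s,\tau))$. The problem reads
$$u(s)=\int_0^1g_0(s,\tau)\nabla U(\tau,y+\tau w+u(\tau))\,d\tau .$$
We have $\int g_0\tau^{-1}d\tau=s\log(1/s)$ and $\int g_0\tau^{-3/2}d\tau\le4s^{1/2}$. The first identity gives the bound on $u$. The second shows that the right side is a contraction, with constant $4\varepsilon$, in the norm $\sup_s s^{-1/2}|u(s)|$. ∎

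We use $(x,y)$ as independent variables. For $y\in\operatorname{supp}\chi_H$ set
$$
\delta=\min(1,H),\quad L=\max(1,H),\quad Q=\langle w\rangle\delta^{-\varepsilon}\log(e/\delta),\quad \mathfrak m=\langle w\rangle^{-m}\log^m(e/\delta).
$$
We write $f\preceq g$ if $f\lesssim Q^Cg$, where $C$ depends only on $d$ and $k$. Finitely many such exponents occur. We take $m=C+d+1$ with $C$ the largest of them. If $0\le\nu<\kappa$ and $\varepsilon$ is small in terms of $\kappa-\nu$, then $(H_\kappa)$ on unit balls gives
$$
\sum_H\int_{\operatorname{supp}\chi_H}Q^C\,\mathfrak m\,\delta^{-\nu}\,dy\lesssim\int\langle x-y\rangle^{-d-1}\min(1,h(y))^{-\kappa}\,dy\lesssim1.\tag{4.2}
$$

Since $s\log(1/s)\le s\log(1/\delta)+\delta$, Lemma 4.1 gives $|X(s)-y|\le2Qs+h(y)/2$. As $h$ is Lipschitz,
$$
Q^{-1}(s+H)\lesssim r(s,X(s))\lesssim Q(s+H),\qquad \langle w\rangle^{-1}R\lesssim L\lesssim\langle w\rangle R.\tag{4.3}
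$$
Using also $r\ge s$, we find
$$
|V(s)-w|\le\Theta:=\varepsilon\int_0^1\frac{d\tau}{r(\tau,X(\tau))}\le\varepsilon\big(C+\log(Q/\delta)\big).\tag{4.4}
$$
Consequently $e^\Theta\preceq1$ and $\Theta\preceq\varepsilon$. Moreover $\langle v'\rangle^{-m}\lesssim\mathfrak m$ whenever $|v'-w|\le\Theta$.

Let $B(s)=\nabla^2U(s,X(s))$. Let $P(\cdot,\tau)$ and $S$ be the matrix solutions of $J''+BJ=0$ with
$$P(\tau,\tau)=0,\quad\partial_sP(\tau,\tau)=I,\qquad S(0)=I,\quad S'(0)=0 .$$
Since $B$ is symmetric, conservation of the Wronskian gives $P(\tau,s)=-P(s,\tau)^T$.

**Lemma 4.2.** *For $0\le\tau<s\le1$, the matrix $P(s,\tau)/(s-\tau)$, its inverse, and $\partial_sP(s,\tau)$ have norms $\preceq1$.*

*Proof.* Put $\theta=s-\tau$. As long as $P$ is invertible, $N=\theta\,\partial_sP\,P^{-1}-I$ satisfies
$$(\theta N)'=-N^2-\theta^2B,\qquad (P/\theta)'=\theta^{-1}N\,(P/\theta),$$
and $N=O(\theta^2)$ near $\theta=0$. Since $\theta^2|B|\le\varepsilon\le1/8$, a continuity argument gives $|N|\le2\varepsilon$. By Fubini's theorem,
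$$\int\frac{|N|}\theta\,ds\le\int\frac{|N|^2+\theta^2|B|}{\theta}\,ds\le\frac14\int\frac{|N|}\theta\,ds+\Theta .$$
Hence $|(P/\theta)^{\pm1}|\le e^{2\Theta}$. In particular, $P$ stays invertible up to $s=1$. Finally, $\partial_sP=(I+N)P/\theta$. ∎

By the inverse function theorem, the characteristic is a $C^{n+3}$ function of $(x,y)$ for $y\notin\Sigma$. The matrix $\partial_yX$ solves the Jacobi equation with boundary values $I$ and $0$. Therefore
$$
\partial_yX(s)=P(1,s)^TP(1,0)^{-T},\qquad dv=\mathcal J\,dy,\quad\mathcal J=\det P(1,0)^{-1},\tag{4.5}
$$
where $v=V(1)$.

Let $Z$ denote any of the constant vector fields
$$
\delta\partial_{y_i},\qquad D_i=\begin{cases}\partial_{x_i},&H<1,\\ H(\partial_{x_i}+\partial_{y_i}),&H\ge1.\end{cases}
$$
They are chosen so that
$$
L\,\partial_{x_i}\int f\,dy=\int D_if\,dy,\qquad |Zy|\le H,\quad|Zw|\le1,\quad|Z(y+sw)|\le s+H.\tag{4.6}
$$
Put $\lambda_\alpha=\lambda^{(|\alpha|-2)_+}$. We write $f=\mathcal O(c)$ if $|Z^\alpha f|\preceq c\lambda_\alpha$ for all $|\alpha|\le n+2$. Then $\mathcal O(c)\,\mathcal O(c')=\mathcal O(cc')$. For nonzero multi-indices with $\alpha_1+\dots+\alpha_j=\alpha$ we also have
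$$
\lambda^{(j-2)_+}\lambda_{\alpha_1}\cdots\lambda_{\alpha_j}\le\lambda_\alpha.\tag{4.7}
$$

**Proposition 4.3.** *For $1\le|\alpha|\le n+2$,*
$$|Z^\alpha X(s)|\preceq(s+H)\lambda_\alpha,\qquad|Z^\alpha V(0)|\preceq\lambda_\alpha .$$
*Moreover, for $\tau<s$,*
$$P(s,\tau)^{\pm1}=\mathcal O\big((s-\tau)^{\pm1}\big),\qquad\mathcal J=\mathcal O(1),\qquad S(s)-I=\mathcal O(\varepsilon s/H).$$

*Proof.* The solution of $J''+BJ=f$ with $J(0)=J(1)=0$ is
$$J(s)=J_0(s)-P(s,0)P(1,0)^{-1}J_0(1),\qquad J_0(s)=\int_0^sP(s,\tau)f(\tau)\,d\tau .$$
By Lemma 4.2, $|J(s)|/s+|J'(s)|\preceq\int_0^1|f|$.

We apply this to $J=Z^\alpha u$ and argue by induction on $|\alpha|$. The source $f$ consists of $-BZ^\alpha(y+sw)$ and of terms $\nabla^{j+1}U\,(Z^{\alpha_1}X,\dots,Z^{\alpha_j}X)$ with $j\ge2$. By (4.1), (4.3), (4.6) and (4.7), $|f|\preceq\lambda_\alpha(s+H)^{-1}$. Since $\int_0^1(s+H)^{-1}ds\preceq1$, the first two bounds follow.

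The chain rule now gives $B=\mathcal O(\varepsilon(s+H)^{-2})$. For $\alpha\ne0$,
$$Z^\alpha P(s,\tau)=-\sum_{0\ne\beta\le\alpha}\binom\alpha\beta\int_\tau^sP(s,s')\,Z^\beta B(s')\,Z^{\alpha-\beta}P(s',\tau)\,ds' .$$
As $\int_0^1s'(s'+H)^{-2}ds'\preceq1$, induction yields $P=\mathcal O(s-\tau)$. The bounds for $P^{-1}$ and $\mathcal J$ follow by differentiating the inverse and using Lemma 4.2. The last bound follows from $S(s)-I=-\int_0^sP(s,\tau)B(\tau)\,d\tau$. ∎

## 5. The initial data term

**Proposition 5.1.** *We have $\|F[U,g]\|_{L^1_v}\lesssim[g]_a\,r^{-a}$ and $|\nabla^n\mathcal I(U,g)|\lesssim[g]_a\,r^{-a}(\lambda/r)^n$.*

*Proof.* By Lemma 4.1 and (4.5),
$$\mathcal I(U,\chi_Hg)(1,x)=\int(\chi_Hg)(y,V(0))\,\mathcal J\,dy .$$
The integrand is $\mathcal O([g]_aH^{-a}\mathfrak m)$ by Proposition 4.3. By (4.6), the derivative $L^n\nabla_x^n$ acts on it as $D^n$. Since $H=L\delta$, we conclude with (4.3) and with (4.2) for $\nu=a$. For $n=0$ the argument allows absolute values under the integral. ∎

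## 6. The reaction term

Let $[g]_0\lesssim1$. The differential of the flow from time $0$ to time $s$ is the symplectic matrix $\left(\begin{smallmatrix}S&P\\S'&P'\end{smallmatrix}\right)$, where $P=P(s,0)$. Inverting it gives
$$
(\nabla_vF[U,g])(s,X(s),V(s))=\big(S(s)\nabla_vg-P(s,0)\nabla_xg\big)(y,V(0)).\tag{6.1}
$$
Let $W_H$ be $\mathcal J$ times the right side, with $\chi_Hg$ in place of $g$. By Proposition 4.3,
$$
\mathcal R(U,g)\psi(1,x)=\int_0^1\sum_H\mathcal T_{s,H}\,ds,\qquad\mathcal T_{s,H}=\int\nabla\psi(s,X(s))\cdot W_H\,dy,\qquad W_H=\mathcal O\Big(\frac{s+H}H\,\mathfrak m\Big).\tag{6.2}
$$

**Lemma 6.1.** *If $|\nabla\psi|\le r^{-1-a}$, then $\sum_H\int_0^1\!\int|\nabla\psi(s,X(s))||W_H|\,dy\,ds\lesssim R^{-a}$.*

*Proof.* Use (4.2), (4.3) and the bound
$$H^{-1}\int_0^1(s+H)^{-a}ds\lesssim L^{-a}\delta^{-\max(1,a)}\log(e/\delta).\qquad∎$$

This estimate loses one derivative, which we now recover. Call $\psi$ a *$(\lambda,a)$-atom* if $|\nabla^j\psi|\le r^{-a}(\lambda/r)^j$ for $j\le k+5$ and, when $\lambda>1$,
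$$\psi=\Delta\Psi,\qquad|\nabla^j\Psi|\le r^{-a}(\lambda/r)^{j-2}\quad(j\le k+5).$$

**Proposition 6.2.** *For every $(\lambda,a)$-atom $\psi$, $\ |\nabla^n\mathcal R(U,g)\psi|\lesssim r^{-a}(\lambda/r)^n$.*

*Proof.* Fix $c\in(0,1)$ with $\nu:=\max(2,a)+2c<\kappa$, and put $\Lambda=\lambda/R$. We prove the more precise estimate
$$
\sum_H|\nabla^n\mathcal T_{s,H}|\lesssim R^{-a}\Lambda^n\,e_\Lambda(s),\qquad e_\Lambda(s)=\frac{s^{c-1}}{(1+\Lambda)^c}+\frac{\Lambda}{(1+\Lambda(1-s))^{1+c}}.\tag{6.3}
$$
It suffices because $\int_0^1e_\Lambda\,ds\lesssim1$.

**(1) Two bounds for $\mathcal T_{s,H}$.** Each field $D$ applied to the integrand in (6.2) costs a factor $\preceq\lambda$. So the integrand of $L^n\nabla^n\mathcal T_{s,H}$ is
$$\preceq\lambda^n\,\mathfrak m\,\frac\lambda H(s+H)^{-a}.$$

For $\lambda>1$ we can also integrate by parts. By (4.5) and Proposition 4.3, the matrix $M=(1-s)(\partial_yX(s))^{-1}$ is $\mathcal O(1)$. For any function $\varphi$,
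$$(\partial_i\varphi)(X(s))=\frac1{\delta(1-s)}\sum_jM_{ji}\,\delta\partial_{y_j}\big[\varphi(X(s))\big].$$
Using this twice in $\nabla\psi=\Delta\nabla\Psi$, we obtain
$$\mathcal T_{s,H}=\frac1{\delta^2(1-s)^2}\int\nabla\Psi(s,X(s))\cdot\widetilde W_H\,dy,\qquad|D^j\widetilde W_H|\preceq\lambda^j\,\frac{s+H}H\,\mathfrak m\quad(j\le n).$$
Here we used that the first two derivatives in the definition of $\mathcal O$ cost no power of $\lambda$. This improves the previous bound by the factor $q^2$, where
$$q=\frac{s+H}{\lambda\delta(1-s)} .$$
For $\lambda=1$ we have $q\ge1$. So in all cases
$$
L^n|\nabla^n\mathcal T_{s,H}|\lesssim\lambda^n\,\mathfrak b\int_{\operatorname{supp}\chi_H}Q^C\mathfrak m\,dy,\qquad\mathfrak b=\frac\lambda H(s+H)^{-a}\min(1,q)^2 .
$$

**(2) Summation.** If $s\ge1/2$, then $s+H\approx L$ and $H=L\delta$. Hence
$$\mathfrak b\lesssim\frac{L^{-a}\delta^{-1}(\lambda/L)}{(1+\delta(\lambda/L)(1-s))^{1+c}}\le\frac{L^{-a}\delta^{-2-c}(\lambda/L)}{(1+(\lambda/L)(1-s))^{1+c}} .$$
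If $s\le1/2$, we use $\min(1,q)^2\le q\min(1,q)^c$ and $q\lesssim L/(\lambda\delta)$ to get
$$\mathfrak b\lesssim\frac{(s+H)^{1-a}}{H\delta}\,\delta^{-c}(1+\lambda/L)^{-c}.$$
The fraction is $\lesssim L^{-a}$ if $H\ge1$, and $\lesssim s^{c-1}\delta^{-\max(2,a)-c}$ if $H<1$.

In both ranges of $s$, therefore, $\mathfrak b\lesssim L^{-a}\delta^{-\nu}e_{\lambda/L}(s)$. By (4.3) we may replace $L$ by $R$ at the cost of a power of $Q$. Then (4.2) gives (6.3). ∎

**Proposition 6.3.** *There is $c_1>0$ such that, if $[f_0]_0\le\varepsilon$ and $\psi$ is a $(\lambda,a)$-atom,*
$$|\mathcal R(U,F_0)\psi-\mathcal R_0\psi|\lesssim\varepsilon^{c_1}r^{-a}.$$

*Proof.* By continuity it suffices to consider those $x$ for which almost every characteristic starts outside $\Sigma$. Let $K\ge2$ and
$$I=\{s\in[1/K,1]:\ 1-s\le K/\Lambda\}.$$
The integral of $e_\Lambda$ over $[0,1]\setminus I$ is $O(K^{-c})$; note that the second restriction matters only if $\Lambda>K$. By (6.3), these times contribute $O(K^{-c}R^{-a})$ to each of the two operators.

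For $s\in I$ we compare the integrands at the same $v$. We have
$$|X(s)-x+(1-s)v|\le\varepsilon(1-s)\le\varepsilon K/\Lambda .$$
On the segment joining $X(s)$ to $x-(1-s)v$, we have $r\gtrsim R/(K\langle v\rangle)$. Therefore
$$|\nabla\psi(s,X(s))|\lesssim(K\langle v\rangle)^{a+1}\Lambda R^{-a},$$
$$|\nabla\psi(s,X(s))-\nabla\psi(s,x-(1-s)v)|\lesssim\varepsilon K(K\langle v\rangle)^{a+2}\Lambda R^{-a}.$$
By (6.1), Proposition 4.3 and (4.4),
$$|\nabla_vF(s,X(s),V(s))-\nabla\mu(v)|\preceq\varepsilon\delta^{-1}\mathfrak m .$$
Integrate with $dv=\mathcal J\,dy$, and use (4.2) and $|I|\le K/\Lambda$. The times in $I$ contribute $O(\varepsilon K^{a+4}R^{-a})$ to the difference. Choosing $K=2\varepsilon^{-1/(a+5)}$ completes the proof. ∎

## 7. Proof of Theorems 1.1 and 1.2

Let $\mathfrak B=\{U:\|U\|_{\sigma,0}\le\varepsilon_1\}$.

**Proposition 7.1.** *Let $\varepsilon_1$ be small and $[f_0]_0\le\varepsilon_1$. For $U,U'\in\mathfrak B$ and $b\in\{0,2,a\}$,*
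$$\|\mathcal F(U)\|_{\sigma,b}\le C[f_0]_b+\tfrac12\|U\|_{\sigma,b},\qquad\|\mathcal F(U)-\mathcal F(U')\|_{\sigma',b}\le\tfrac12\|U-U'\|_{\sigma',b}.$$

*Proof.* **(1)** Write $U=\sum_{j\ge0}U_j$ as in Lemma 9.2(i), and put $U_{<j}=\sum_{i<j}U_i$. For $0\le\theta\le1$ and $n\le k+5$,
$$|\nabla^n(U_{<j}+\theta U_j)|\lesssim\varepsilon_1r^{-n}\sum_{i\le j}2^{i(n-\sigma)}\lesssim\varepsilon_1r^{-n}2^{j(n-4)_+}.$$
So this potential is $(2^j,k+1)$-admissible, with $\varepsilon=C\varepsilon_1$. Since $U_{<j}\to U$ in $\mathcal C^{\sigma'}_0$ and $\sigma'>1$, identity (2.2) and Lemma 6.1 give
$$\mathcal I(U,F_0)-1-\mathcal R_0U=\mathcal I(0,f_0)+\sum_{j\ge0}\int_0^1\big(\mathcal R(U_{<j}+\theta U_j,F_0)-\mathcal R_0\big)U_j\,d\theta .$$
Call the $j$-th summand $u_j$. By Propositions 6.3 and 6.2,
$$|u_j|\lesssim\varepsilon_1^{c_1}2^{-j\sigma}r^{-b}\|U\|_{\sigma,b},\qquad|\nabla^{k+1}u_j|\lesssim2^{-j\sigma}r^{-b}(2^j/r)^{k+1}\|U\|_{\sigma,b}.$$
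Lemma 9.2(ii) and Proposition 5.1 yield, for some $c_2>0$,
$$
\|\mathcal I(U,F_0)-1-\mathcal R_0U\|_{\sigma,b}\lesssim[f_0]_b+\varepsilon_1^{c_2}\|U\|_{\sigma,b}.\tag{7.1}
$$
In the same way, $\|\mathcal R_0U\|_{\sigma,b}\lesssim\|U\|_{\sigma,b}$. Since Hölder spaces are algebras, Assumption 2 gives $\|A(U)\|_{\sigma,b}\lesssim\varepsilon_1\|U\|_{\sigma,b}$. The first claim now follows from Proposition 3.2.

**(2)** Let $\psi=U-U'$. The potential $U'+\theta\psi$ is $(\lambda,k-4)$-admissible for every $\lambda\ge1$, and $k-4>\sigma'$. Decompose $\psi$ into atoms in (2.2). Propositions 6.2 and 6.3 and Lemma 9.2(ii) give
$$\|\mathcal I(U,F_0)-\mathcal I(U',F_0)-\mathcal R_0\psi\|_{\sigma',b}\lesssim\varepsilon_1^{c_2}\|\psi\|_{\sigma',b}.$$
Also $\|A(U)-A(U')\|_{\sigma',b}\lesssim\varepsilon_1\|\psi\|_{\sigma',b}$. We conclude again by Proposition 3.2. ∎

*Proof of Theorem 1.1.* Take $\varepsilon_0=\varepsilon_1/(2C)$, with $C\ge1$ as in Proposition 7.1. The ball $\mathfrak B$ is complete in the metric of $\mathcal C_0^{\sigma'}$, and $\mathcal F$ is a contraction of $\mathfrak B$ in that metric. This proves existence and uniqueness.

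The iterates starting from $0$ satisfy $\|\cdot\|_{\sigma,b}\le2C[f_0]_b$, and so does their limit. Together with (7.1) and the bound on $\mathcal R_0U$, this proves (i).

Starting the iteration from any $U'\in\mathfrak B$ gives
$$
\|U-U'\|_{\sigma',b}\le2\|\mathcal F(U')-U'\|_{\sigma',b},\tag{7.2}
$$
with no need to know beforehand that the left side is finite. In case (ii),
$$\mathcal F(U')-U'=\mathcal G\,\mathcal I(U',f_0-f_0').$$
Its $\mathcal C_a^{\sigma'}$ norm is $\lesssim[f_0-f_0']_a$, by Proposition 3.2 and Proposition 5.1 with $\lambda=1$ and $n\le k-4$. In case (iii),
$$\mathcal F(U^0)-U^0=\ell^2\mathcal G\Delta U^0,\qquad\|\Delta U^0\|_{\sigma',2}\lesssim\|U^0\|_{\sigma,0}\lesssim[f_0]_0 .$$
Thus (7.2) gives both estimates on the potentials.

For the distributions, write
$$F-F'=\big(F[U,F_0]-F[U',F_0]\big)+F[U',f_0-f_0'].$$
The first term is bounded in $L_v^1$ by (2.1) and Lemma 6.1, and the second by Proposition 5.1. ∎

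*Proof of Theorem 1.2.* For $\ell=0$, the dilations $(t,x)\mapsto(\lambda t,\lambda x)$ preserve the equation, the datum $f_*$ and the ball $\mathfrak B$. By uniqueness the solution is self-similar. Statement (i) follows from Theorem 1.1(ii) and (iii), since $r\ge t$.

If $\Phi$ is constant, the self-similar solution evolves by free transport and has constant density. Hence $\int f_*(z-v,v)\,dv$ is constant in $z$. Letting $z\to\infty$ along the direction $\omega$ shows that $\int f_*(\omega,v)\,dv$ is constant. With (i), this proves (ii).

For (iii), put $\tau=\log t$, $z=X/t$ and $q=V-z$. By (i),
$$\dot z=q,\qquad\dot q=-q-\nabla\Phi(z)+O(e^{-a\tau})\qquad(\tau\ge0).$$
So $q$ and $\dot q$ are bounded, and
$$\frac d{d\tau}\Big(\frac12|q|^2+\Phi(z)\Big)=-|q|^2+O(e^{-a\tau}).$$
Since $\Phi$ is bounded, $q\in L^2(d\tau)$, and therefore $q\to0$. Integrate the equation for $q$ over $[\tau,\tau+1]$. As $\nabla\Phi$ is Lipschitz, we obtain $\nabla\Phi(z)\to0$, and then $\nabla\Phi(V)\to0$. ∎

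## 8. Proof of Theorem 1.3

We construct a solution with zero field that becomes Penrose unstable, and add a small wave that generates no field before that time. Freely streaming backgrounds were used to study echoes in [1, 23]. For instability near Penrose-unstable profiles, see [8, 10]. We may assume $\beta\le1/2$. In this section, constants may depend on everything except $\lambda$ and $t_*$.

**(1) The background.** Choose an integer $b\ge3$ with $\log2/\log b<2-\kappa'$. Let
$$\mathcal K_n=\Big\{\sum_{0\le i<n}e_ib^i:\ e_i\in\{0,1\}\Big\},\qquad\mathcal K=\bigcup_n\mathcal K_n,\qquad h=1+\operatorname{dist}\big(\cdot,\{0\}\times\mathcal K\times\mathbb R^{d-2}\big).$$
Remark 1.4, with $D=d-2+\log2/\log b$, gives $(H_{\kappa'})$.

Take a nonzero smooth $\varphi\ge0$ supported in the disc of radius $1/3$ in $\mathbb R^2$. Let $q(v)=q_1(v_3)\prod_{i\ne3}q_0(v_i)$, where $q_0,q_1\in C_c^\infty(\mathbb R)$ are real, $q_0\ge0$, $q_0(0)>0$ and $\int q_1=0$. With $v''=(v_3,\dots,v_d)$, put
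$$\Xi(\zeta)=\iint\frac{\varphi(y)\,q(0,0,v'')}{(\zeta+i(v_3-y_1))^2}\,dy\,dv'',\qquad\operatorname{Re}\zeta>0 .$$
The equation $\Xi(1)=0$ imposes two real linear conditions on $q_1$, and we choose $q_1\ne0$ satisfying them. Then $\Xi\not\equiv0$, because $\Xi$ is a nonzero multiple of the Laplace transform of $s\,\widehat{q_1}(s)\widehat\varphi(-s,0)$.

Set
$$g(x,v)=\epsilon\,q(v)\sum_{j\in\mathcal K_n}\varphi(x_1,x_2-j),$$
and let $\lambda\ge1$ be a power of $b$. Since $\lambda\mathcal K\subset\mathcal K$, we have $h\le2\lambda$ on the support of $g(x/\lambda,v)$. The bumps are disjoint, so $[g(\cdot/\lambda,\cdot)]_0\le C\epsilon$ with $C$ independent of $n$ and $\lambda$. Fix $\epsilon>0$ with $C\epsilon\le\varepsilon/2$. The function
$$F^\lambda(t,x,v)=\mu(v)+g\big((x-tv)/\lambda,v\big)$$
has density $1$, as one sees by integrating in $v_3$. So it solves (1.1) with $U=0$.

**(2) An unstable profile.** At $x=0$ and $t=T:=\lambda t_0$, the profile of $F^\lambda$ is $\mu^\flat(v)=\mu(v)+g(-t_0v,v)$. For $\operatorname{Re}p>0$,
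$$D_{\mu^\flat}(p,\xi)=1+\frac{|\xi|^2}{1+|\xi|^2}\int\frac{\mu^\flat(v)}{(p+i\xi\cdot v)^2}\,dv .$$
In the $j$-th bump, substitute $y=(-t_0v_1,-t_0v_2-j)$. With $\mathbf e_i$ the coordinate vectors, we find
$$D_{\mu^\flat}\big(\zeta/t_0,\ \mathbf e_1+\mathbf e_3/t_0\big)\longrightarrow D_\mu(0,\mathbf e_1)+\epsilon2^{n-1}\Xi(\zeta)\qquad(t_0\to\infty),$$
locally uniformly on $\operatorname{Re}\zeta>0$. Apply Rouché's theorem on a small circle around $\zeta=1$. For $n$ large and then $t_0\ge1$ large, $D_{\mu^\flat}$ has a zero with $\operatorname{Re}p>0$. We fix such $n$ and $t_0$.

Let $\gamma$ be the supremum of $\operatorname{Re}p$ over all zeros of $D_{\mu^\flat}$. It is positive, and the formula above shows that it is finite. Put $N=k+5$, and choose $\eta\in(0,\gamma)$ with
$$
\frac{2\eta(N+1)}{\gamma-\eta}<\frac\beta3.\tag{8.1}
$$
Fix a zero $(p_0,\xi)$ with $\operatorname{Re}p_0>\gamma-\eta$. Necessarily $\xi\ne0$.

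The density equation linearized at $\mu^\flat$ is $\rho=S+K^\flat*_{t,x}\rho$, where
$$K^\flat(t,x)=\int\nabla Y_1(x-tv)\cdot\nabla\mu^\flat(v)\,dv .$$
Let $M=4N+4$. The kernel $K^\flat$ belongs to the convolution algebra
$$\mathfrak A=L^1\big(\mathbb R_+\times\mathbb R^d,\ e^{-(\gamma+\eta)t}(1+|x|)^M\,dt\,dx\big).$$
Its Laplace–Fourier transform is $1-D_{\mu^\flat}$, which omits the value $1$ on $\operatorname{Re}p\ge\gamma+\eta$. By the Wiener–Gelfand lemma, the solution is $\rho=S+G^\flat*S$ with $G^\flat\in\mathfrak A$.

**(3) The added wave.** Choose a Schwartz function $\phi(v)$ with $\widehat\phi\in C_c^\infty(B(\xi,|\xi|/2))$ and
$$\int_0^\infty e^{-p_0t}\widehat\phi(t\xi)\,dt\ne0 .$$
The source $e^{i\xi\cdot x}\widehat\phi(t\xi)$ produces a linear density $e^{i\xi\cdot x}\alpha(t)$, with $|\alpha(t)|\lesssim e^{(\gamma+\eta)t}$. If $\alpha$ were $O(e^{(\gamma-\eta)t})$, the Laplace transform of its equation at $p_0$ would contradict $D_{\mu^\flat}(p_0,\xi)=0$. So there are arbitrarily large times $t_*$ with $|\alpha(t_*)|\ge e^{(\gamma-\eta)t_*}$. Given such a time, let $\lambda$ be the power of $b$ with
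$$
\lambda^{N+1}\le e^{(\gamma-\eta)t_*}<(b\lambda)^{N+1}.\tag{8.2}
$$
In particular $t_*\lesssim\log\lambda$.

Take a real Schwartz function $\chi$ with $\chi(0)=1$ and $\widehat\chi$ supported in the unit ball. Define
$$u_0(x,v)=\lambda^{-N}\chi(x/\lambda)\operatorname{Re}\big(e^{i\xi\cdot x}\phi(v)\big),\qquad f_0(x,v)=g(x/\lambda,v)+u_0(x+Tv,v).$$
Since $h(x)\lesssim\lambda\langle(x+Tv)/\lambda\rangle\langle v\rangle$, the second term of $f_0$ has norm $O(\lambda^{k+4-N})$. Thus $[f_0]_0\le\varepsilon$ for large $\lambda$.

By the supports of $\widehat\chi$ and $\widehat\phi$, we have $\int u_0(x-(t-T)v,v)\,dv=0$ for $t\le T$. So the free evolution $F^{\rm fr}$ of $\mu+f_0$ has density $1$ on $[0,T]$. For any solution as in the theorem, $F-F^{\rm fr}$ is the integral of $\nabla U\cdot\nabla_vF^{\rm fr}$ along the characteristics. Hence, for $t\le T$,
$$\|E(t)\|_{L^\infty}\lesssim\|\rho(t)\|_{L^\infty}\le C'\int_0^t\|E(s)\|_{L^\infty}\,ds$$
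with a finite constant $C'$. By Gronwall's lemma, $E=0$ on $[0,T]$.

**(4) Growth.** Move the origin of time to $T$. Suppose, for contradiction, that $|E|\le T^{-\beta}\le\lambda^{-\beta}$ on $[0,t_*]$. For $s\le t\le t_*$ we then have
$$
|X(s)-x+(t-s)v|+|V(s)-v|\lesssim\lambda^{-\beta}\log^2\lambda.\tag{8.3}
$$
Since $F$ is transported, this implies $|\rho|\lesssim1$. Moreover,
$$\rho(t,x)=\int u_0(X(0),V(0))\,dv+\int_0^t\!\!\int(\nabla U\cdot\nabla_vF^\lambda)(s,X(s),V(s))\,dv\,ds .$$

Let $\|\rho\|_*=\sup_x(1+\lambda^{-1/2}|x|)^{-M}|\rho(x)|$. Since $U=Y_1*\rho$, this norm controls the local $C^{1/2}$ norm of $\nabla U$ with the same weight. Put $\varrho(t)=\sup_{s\le t}\|\rho(s)\|_*$. We make three replacements in the formula for $\rho$. The errors are measured in $\|\cdot\|_*$, up to powers of $\log\lambda$.

- Replacing the characteristics by straight lines costs $\lambda^{-\beta/2}(\lambda^{-N}+\varrho(t))$, by (8.3).
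- Replacing $\chi((x-tv)/\lambda)$ by $1$ costs $\lambda^{-N-1/2}$.
- Replacing $\nabla_vF^\lambda$ by $\nabla\mu^\flat$ costs $\lambda^{-1/4}\varrho(t)+\lambda^{-N-1}$. Indeed, at $(s,z,v)$ their difference is $O(\min(1,(s+|z|)/\lambda))$, with compact support in $v$. This gives the first term for $|x|\le\lambda^{3/4}$. For larger $|x|$, the weight is at most $\lambda^{-N-1}$ and $|\nabla U|\le1$.

Therefore
$$\rho=\lambda^{-N}\operatorname{Re}\big(e^{i\xi\cdot x}\widehat\phi(t\xi)\big)+K^\flat*\rho+\mathcal E,\qquad\|\mathcal E(t)\|_*\lesssim\lambda^{-\beta/3}\big(\lambda^{-N}+\varrho(t)\big).$$
Let $\rho_{\rm lin}=\lambda^{-N}\operatorname{Re}(e^{i\xi\cdot x}\alpha(t))$ and
$$\mathcal Y=\sup_{t\le t_*}e^{-(\gamma+\eta)t}\|(\rho-\rho_{\rm lin})(t)\|_* .$$
Since $G^\flat\in\mathfrak A$, we have $\mathcal Y\lesssim\lambda^{-\beta/3}(\lambda^{-N}+\mathcal Y)$. Hence $\mathcal Y\lesssim\lambda^{-N-\beta/3}$ for large $\lambda$.

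Choose $x$ with $|x|\le2\pi/|\xi|$ and $\rho_{\rm lin}(t_*,x)=\lambda^{-N}|\alpha(t_*)|$. By (8.1) and (8.2), for large $\lambda$,
$$\rho(t_*,x)\ge\lambda^{-N}e^{(\gamma-\eta)t_*}\big(1-C\lambda^{-\beta/3}e^{2\eta t_*}\big)\ge\lambda/2 .$$
This contradicts $|\rho|\lesssim1$. ∎

## 9. Appendix

**Lemma 9.1.** *Assumption 3 implies $(H_\kappa)$ for some $\kappa\in(2,d]$.*

*Proof.* Consider a ball $B(x,R)$. If $h(x)>2R$, then $h$ is comparable to a constant on it. Otherwise $h\le3R$ there, and $(H_2)$ bounds the average of $h^{-2}$ by $C\inf_{B(x,R)}h^{-2}$. So $h^{-2}$ is an $A_1$ weight. By the reverse Hölder inequality [5], there is $q>1$ such that the $L^q$ average of this weight on any ball is at most a constant times its $L^1$ average. Take $\kappa=\min(2q,d)$. ∎

**Lemma 9.2.** *Let $s\in\{\sigma,\sigma'\}$.*

*(i) Every $u\in\mathcal C^s_a$ has a decomposition $u=\sum_{j\ge0}u_j$, independent of $s$ and $a$, in which $u_j$ is $C2^{-js}\|u\|_{s,a}$ times a $(2^j,a)$-atom. The series converges in $\mathcal C^{s_1}_a$ for every non-integer $s_1<s$.*

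*(ii) Let $n>s$ be an integer and $0<\eta\le1$. If $|u_j|\le\eta2^{-js}r^{-a}$ and $|\nabla^nu_j|\le2^{-js}r^{-a}(2^j/r)^n$ for all $j\ge0$, then $\|\sum_ju_j\|_{s,a}\lesssim\eta^{1-s/n}$.*

*Proof.* We begin with (ii), which holds for every non-integer $s>0$. Scale to a ball on which $r\approx1$, and let $2^{-Jn}=\eta$. The hypotheses give
$$\|u_j\|_{L^\infty}\lesssim\eta^{1-s/n}2^{-(j+J)s},\qquad\|u_j\|_{W^{n,\infty}}\lesssim\eta^{1-s/n}2^{(j+J)(n-s)} .$$
The claim follows from the interpolation identity $(L^\infty,W^{n,\infty})_{s/n,\infty}=C^s$.

For (i), take a radial $\zeta\in C_c^\infty(B_{1/100})$ with $\widehat\zeta=1+O(|\xi|^{k+3})$, and write $\zeta_\varrho=\varrho^{-d}\zeta(\cdot/\varrho)$. The function $\zeta-\zeta_2$ is radial and has integral zero. By Newton's theorem it equals $\Delta\vartheta$ with $\vartheta\in C_c^\infty(B_{1/50})$. The moments of $\vartheta$ of order at most $k$ vanish.

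Let $(\widetilde\chi_R)_{R\in2^{\mathbb Z}}$ be a partition of unity built like $(\chi_H)$, with $|t|+h(x)$ in place of $h$. Set
$$u_0=\sum_R\zeta_R*_x(\widetilde\chi_Ru),\qquad u_j=\Delta\Psi_j,\quad\Psi_j=\sum_R(2^{-j}R)^2\,\vartheta_{2^{-j}R}*_x(\widetilde\chi_Ru)\quad(j\ge1).$$
The sum of the $u_j$ telescopes to $u$. Each term in the sums over $R$ is supported where $r\approx R$. Taylor's formula and the vanishing moments give
$$|\nabla^n\Psi_j|\lesssim_n2^{-js}\|u\|_{s,a}\,r^{-a}(2^j/r)^{n-2}$$
for all $n$. The bounds for $u_0$ are immediate. Convergence follows by applying (ii), with exponent $s_1$, to the tails of the series. ∎
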